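\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\rel}{\overline{\mathcal A}}
\newcommand{\M}{\mathcal M}
\newcommand{\mass}{\mathbb M}
\newcommand{\D}{\mathbb D}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Le}{\mathcal L}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cart}{{\rm cart}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\id}{{\rm id}}
\newcommand{\Tan}{{\rm Tan}}
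\newcommand{\rest}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\step}[2]{\medskip\noindent{\tt Step #1}. #2\par\smallskip}

\begin{document}
\title{On the relaxed area of graphs in arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in every dimension and codimension, which cartesian currents are limits of smooth graphs with equibounded area, and which are limits in area. In both cases the only obstruction is two-dimensional, and it is measured by \emph{disk-type} surfaces parametrized on the squares of fine grids. This characterizes the domain of the $L^1$-relaxed area functional, and the maps for which its value is the least mass of a cartesian current. In $W^{1,p}$ with $p\geq2$ the obstruction disappears: for every map of this class, the area relaxed in $W^{1,p}$ is the minimum of a Plateau's problem for currents. As applications we compute the relaxed total variation of the Jacobian of every map in $W^{1,p}(\Om;\R^n)$, for $n\geq3$ and $n-1<p<n$, and the $L^1$-relaxed area of maps with an isolated singularity for $n\geq4$.
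\end{abstract}

\section{Introduction}\label{sec:intro}
Let $\Om\subset\R^n$, $n\geq2$, be a bounded connected open set with Lipschitz boundary. The graph of a map $v:\Om\to\R^N$ of class $\mathcal C^1$ has area
$$
\A(v,\Om)=\int_\Om|\M(\grad v)|\,dx,\qquad
|\M(\grad v)|^2=\sum_{\alpha\subseteq\{1,\dots,n\}}|\partial_\alpha v|^2 .
$$
Here $\partial_\emptyset v=1$, and $\partial_\alpha v=\partial_{l_1}v\wedge\dots\wedge\partial_{l_j}v$ collects the minors of $\grad v$ with columns $\alpha=\{l_1<\dots<l_j\}$. The area of the graph of a nonsmooth map $u$ is defined by relaxation:
\begin{equation}\label{eq:rel}
\rel(u,\Om):=\inf\Big\{\liminf_{i\to\infty}\A(v_i,\Om):\ v_i\in\mathcal C^1(\Om;\R^N),\ v_i\to u\text{ in }L^1(\Om;\R^N)\Big\}.
\end{equation}
For $N=1$ this is an integral functional with domain ${\rm BV}(\Om)$. In higher codimension Acerbi and Dal Maso \cite{AD} proved, confirming a conjecture of De Giorgi \cite{DG}, that it is nonlocal. Outside the class where it reduces to an integral it has been computed for very few maps, notably the symmetric triple junction \cite{BP,Sc} and the planar vortex \cite{BES}. The description of its domain is a long-standing problem, see for instance \cite{BSS}.

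The general approach to these questions is due to Giaquinta, Modica and Sou\v cek \cite{GMS}. Along a sequence in \eqref{eq:rel} with equibounded area, the graphs $G_{v_i}$ subconverge to a \emph{cartesian current} $T=G_u+S$ in $U:=\Om\times\R^N$, whose vertical part $S$ fills the holes of the graph of $u$. Let $\cart(u)$ be the class of the cartesian currents with underlying map $u$, and set
$$
\rel(T):=\inf\Big\{\liminf_{i\to\infty}\A(v_i,\Om):\ v_i\in\mathcal C^1(\Om;\R^N),\ G_{v_i}\wto T\Big\}.
$$
Denoting the mass by $\mass$, and with the convention $\min\emptyset=+\infty$, one has
\begin{equation}\label{eq:gap}
\rel(u,\Om)=\min_{T\in\cart(u)}\rel(T)\ \geq\ \min_{T\in\cart(u)}\mass(T).
\end{equation}
The last minimum is a Plateau's problem for currents. To use it, one needs to know when $\rel(T)$ is finite and when $\rel(T)=\mass(T)$. Both properties can fail, see \cite{Ma,GMS93,Mu98}.

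This difficulty is visible in the paper \cite{BPT} of Bellettini, Paolini and Tealdi, which is our starting point. For $n=N=2$ and $u$ jumping on an arc, they bound $\rel(u,\Om)$ from above by filling the hole with a disk-type minimal surface. They remark that their construction does not seem to extend to surfaces of higher genus, nor to a general mass-minimizing cartesian current.

The closest general result is due to Mucci \cite{Mu01}: for $n\geq3$, a \emph{map} can be approximated by smooth maps, with $L^1$ convergence of all the minors, if and only if the same holds for its restriction to almost every $2$-plane. This concerns the case $S=0$, in which the relaxed area has no singular term. When $S\neq0$, approximating sequences have been constructed only for particular classes of maps, as in \cite{AD,BPT,BES,CM}. In the recent paper \cite{MS} their existence is the main hypothesis under which polyconvex functionals are relaxed.

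Our aim is to treat arbitrary cartesian currents. Let us describe the relevant quantity, referring to Section \ref{sec:notation} for the details. A current $T$ has components $T^\alpha$, which are vector measures playing the role of $\partial_\alpha v\,dx$. It also assigns to each $j$-dimensional cell $Q$ of a generic cubic grid in $\Om$ an integral $j$-current $T_Q$ in $\R^N$, which plays the role of $v(Q)$. We approximate the currents of the edges by \emph{curves}, and the currents of the squares by \emph{disks} spanning these curves. If the grid has side $\eps$, we minimize
$$
\eps^{n-1}\sum_{\rm edges}{\rm length}+\eps^{n-2}\sum_{\rm squares}{\rm area}.
$$
Averaging over the translations of the grid and letting $\eps\to0^+$, we obtain the \emph{disk area} $\D(T)\in[0,+\infty]$. It has to be compared with
$$
\mass_2(T):=\sum_{|\alpha|\in\{1,2\}}|T^\alpha|(U).
$$
Our first result is the following.

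\begin{Theorem}\label{teo:primo}
Let $n\geq2$, $N\geq1$, and let $T$ be a cartesian current in $\Om\times\R^N$.
\begin{itemize}
\item[(i)] $\rel(T)$ is finite if and only if $\D(T)$ is finite. More precisely,
$$
\rel(T)\ \leq\ \Le^n(\Om)+\D(T)+\sum_{|\alpha|\geq3}|T^\alpha|(U)\ \leq\ 2^{n/2}\,\rel(T).
$$
\item[(ii)] One always has $\D(T)\geq\mass_2(T)$, and
$$
\rel(T)=\mass(T)\quad\Longleftrightarrow\quad\D(T)=\mass_2(T).
$$
\end{itemize}
Consequently $\rel(u,\Om)$ is finite if and only if $\D(T)<+\infty$ for some $T\in\cart(u)$. In that case equality holds in \eqref{eq:gap} if and only if $\D(T)=\mass_2(T)$ for some $T$ of least mass in $\cart(u)$.
\end{Theorem}

Both $\D(T)$ and $\mass_2(T)$ depend only on the components $T^\alpha$ with $|\alpha|\leq2$. Thus a restriction to disk-type fillings, like the one in \cite{BPT}, is needed on two-dimensional skeleta, and no further restriction arises in higher dimensions. Nothing is assumed on the singularities: $u$ may be unbounded, it may have a jump part and a Cantor part, and $\partial G_u$ may have infinite mass.

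For Sobolev maps we obtain an exact formula with no topological condition. Let $\rel_p(u,\Om)$ be defined as in \eqref{eq:rel}, with strong convergence in $W^{1,p}$ in place of convergence in $L^1$. Let $\cart_p(u)$ be the class of those $G_u+S\in\cart(u)$ such that $S^\alpha=0$ for all $|\alpha|\leq p$.

\begin{Theorem}\label{teo:secondo}
Let $n\geq2$, $N\geq1$, $2\leq p<+\infty$ and $u\in W^{1,p}(\Om;\R^N)$. For every $T\in\cart_p(u)$ there are maps $v_i\in\mathcal C^\infty(\overline\Om;\R^N)$ such that
$$
v_i\to u\ \text{ in }W^{1,p}(\Om;\R^N),\qquad G_{v_i}\wto T,\qquad\A(v_i,\Om)\to\mass(T).
$$
Moreover
\begin{equation}\label{eq:formula}
\rel_p(u,\Om)=\min\big\{\mass(T):\ T\in\cart_p(u)\big\}.
\end{equation}
If $p$ is not an integer, the same formula gives the relaxation with respect to the weak convergence in $W^{1,p}$.
\end{Theorem}

The condition $p\geq2$ is sharp. The homogeneous map $u$ of \cite{GMS93}, from the disk to the plane, belongs to $W^{1,p}$ for every $p<2$, its graph is a cartesian current, and yet $\rel(u,\Om)>\mass(G_u)$.

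Theorem \ref{teo:secondo} has two consequences, proved in Section \ref{sec:appl}. The first concerns the relaxation of polyconvex energies with linear growth in the Jacobian, a problem going back to Marcellini \cite{Mar}. Formulas were known for particular classes of maps, see \cite{FFM,Pa,DP}. Corollary \ref{cor:jac} gives the value at every $u\in W^{1,p}(\Om;\R^n)$, for $n\geq3$ and $n-1<p<n$. The second concerns the original functional \eqref{eq:rel}: if $n\geq4$, equality holds in \eqref{eq:gap} for all $W^{1,2}$ maps with one isolated singularity, in any codimension and with no symmetry (Corollary \ref{cor:point}). On the other hand, when $\mass_2(T)<\D(T)<+\infty$ we determine $\rel(T)$ only up to the factor $2^{n/2}$.

The proofs have two parts. In the first part we extend maps from a low-dimensional skeleton of a grid to the whole grid. On cells of dimension at least three, currents can be replaced by maps of almost the same volume, by the Hurewicz theorem; this is an argument of White \cite{Wh}. The use of generic skeleta and of homogeneous extensions is familiar from \cite{Be,HL}, and the special role of dimension two in the present problem was recognized in \cite{Mu01}. We obtain graphs that converge to $T$ without cancellation in each component. However they look like staircases, and their area is too large by a constant factor.

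The second part, which is the main new point, removes the staircases. As in Federer's strong approximation theorem \cite[4.2.20]{Fe}, one would like to flatten them onto the tangent planes of $T$. To preserve the class of graphs, only deformations of the form $(x,y)\mapsto(\phi(x),\Phi(x,y))$ are available. Since $\phi$ does not depend on $y$, it has to serve at once all the sheets of $T$ lying over the same point, and these may have unrelated tangent planes. We first use $\Phi$ to expand small neighborhoods of finitely many generic slices of $T$, until they account for almost all the vertical area. The slices are selected by averaging, as in the Federer--Fleming projection and in \cite{HaLi}. They lie over rectifiable subsets of $\Om$, which have only one tangent plane at almost every point, and now a single map $\phi$ is enough.

The paper is organized as follows. Section \ref{sec:notation} contains the notation and the definition of $\D(T)$. In Section \ref{sec:lower} we prove the estimate from below. Sections \ref{sec:stair} and \ref{sec:straight} contain the two parts of the construction. Theorems \ref{teo:primo} and \ref{teo:secondo} are proved in Section \ref{sec:proofs}, and the applications in Section \ref{sec:appl}. The classical results on currents that we use are stated in Section \ref{sec:app}.

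\section{Notation}\label{sec:notation}
Points of $U=\Om\times\R^N$ are denoted by $z=(x,y)$, and $\pi(z):=x$, $q(z):=y$. The letter $C$ denotes constants depending only on $n$, $N$ and $p$. For a matrix, $|\cdot|$ is the euclidean norm and $\|\cdot\|$ is the operator norm. Finite measures converge \emph{narrowly} if they converge against bounded continuous functions. Weak convergence of currents is metrizable on sets of bounded mass, which justifies the diagonal arguments below.

If $\alpha\subseteq\{1,\dots,n\}$, then $\bar\alpha$ is its complement, $\R^\alpha$ is the span of $\{e_l\}_{l\in\alpha}$, $x_\alpha$ is the projection of $x$ on $\R^\alpha$, and $e_\alpha:=\bigwedge_{l\in\alpha}e_l$. We set $e_\alpha^*:=\pm e_{\bar\alpha}$, with the sign such that $e_\alpha^*\wedge e_\alpha=e_1\wedge\dots\wedge e_n$. Every $n$-vector of $\R^{n+N}$ can be written uniquely as $\xi=\sum_\alpha e_\alpha^*\wedge\xi^\alpha$ with $\xi^\alpha\in\Lambda_{|\alpha|}\R^N$. In particular
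$$
\M(\grad v):=(e_1+\partial_1v)\wedge\dots\wedge(e_n+\partial_nv)=\sum_\alpha e_\alpha^*\wedge\partial_\alpha v .
$$
The components of a current $T=\vec T\,\|T\|$ of finite mass are the vector measures $T^\alpha:=\vec T^\alpha\|T\|$. For a function $\varphi$ on $\Om$ and an $|\alpha|$-form $\omega$ on $\R^N$ we write $T^\alpha(\varphi\,\omega):=\int\varphi(x)\langle\omega(y),\vec T^\alpha\rangle\,d\|T\|$. The graph $G_v$ is the current with components $(\id,v)_\#(\partial_\alpha v\,\Le^n)$, where approximate derivatives are used if $v\in{\rm BV}$.

\begin{Definition}[\textbf{Cartesian currents}]
For $u\in L^1(\Om;\R^N)$, $\cart(u)$ is the class of the integer rectifiable $n$-currents $T$ in $U$ with finite mass, with no boundary in $U$, and with $T^\emptyset=(\id,u)_\#\Le^n$.
\end{Definition}

Let $T\in\cart(u)$. At $\|T\|$-a.e.\ $z$ it has an approximate tangent plane $\Tan(z)$, and we set
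$$
V(z):=\{y\in\R^N:(0,y)\in\Tan(z)\},\qquad j(z):=\dim V(z)=\min\{|\alpha|:\vec T^\alpha(z)\neq0\}.
$$
By Theorem \ref{teo:structure}, $T\rest\{j=0\}=G_u$. Hence each of the following conditions is equivalent to $T\in\cart_p(u)$:
\begin{itemize}
\item[-] for $\|T\|$-a.e.\ $z$, either $j(z)=0$ or $j(z)>p$;
\item[-] $T^\alpha\ll T^\emptyset$ for all $|\alpha|\leq p$.
\end{itemize}

\begin{Definition}[\textbf{Local approximation}]
A \emph{local approximation} of $T$ is a sequence of locally Lipschitz maps $v_i:\Om_i\to\R^N$ such that $\sup_i\A(v_i,\Om_i)<+\infty$ and $G_{v_i}\wto T$. Here the sets $\Om_i\subseteq\Om$ are open, and each compact subset of $\Om$ is contained in $\Om_i$ for $i$ large. Functions on $\Om_i$ are extended by zero when needed.
\end{Definition}

\begin{Remark}\label{rem:equi}
Let $(v_i)$ be a local approximation of $T\in\cart(u)$. Since $G_{v_i}^\emptyset\wto T^\emptyset$, we have $v_i\to u$ in measure. If $\Om_i=\Om$, the convergence holds in $L^1$, by the Poincar\'e inequality and Rellich's theorem.

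If $(g_i)$ is equi-integrable, a subsequence converges weakly in $L^1$ to some $g$. Then $(\id,v_i)_\#(g_i\Le^n)$ converges narrowly to $(\id,u)_\#(g\Le^n)$, which is absolutely continuous with respect to $T^\emptyset$. In particular, if $(\partial_\alpha v_i)$ is equi-integrable for all $|\alpha|\leq p$, then $T\in\cart_p(u)$.
\end{Remark}

\begin{Lemma}\label{lem:boundary}
Let $(v_i)$ be a local approximation of $T$ and let $p\geq1$. There are $w_i\in\mathcal C^\infty(\overline\Om;\R^N)$ such that $G_{w_i}\wto T$ and
$$
\limsup_i\A(w_i,\Om)\leq\limsup_i\A(v_i,\Om_i),\qquad
\limsup_i\int_\Om|\grad w_i|^p\leq\limsup_i\int_{\Om_i}|\grad v_i|^p .
$$
\end{Lemma}
\begin{proof}
Since $\partial\Om$ is Lipschitz, there is a smooth vector field whose flow satisfies $\theta_s(\overline\Om)\subset\Om$ for small $s>0$. For $i$ large, $v_i\circ\theta_s$ is Lipschitz in a neighborhood of $\overline\Om$. The composition increases the two integrals at most by a factor $1+O(s)$, and $G_{v_i\circ\theta_s}(\omega)=G_{v_i}((\theta_s^{-1}\times\id)^*\omega)$ for every test form $\omega$ in $U$. We mollify $v_i\circ\theta_s$, let $i\to\infty$ and then $s\to0^+$, and take a diagonal sequence.
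\end{proof}

We now define the disk area. For $\eps>0$ and $a\in[0,\eps)^n$, let $K=K(\eps,a)$ be the complex formed by those closed cubes of the grid with vertices $a+\eps\Z^n$ that are contained in $\Om$, and by their faces. We denote by $K^j$ the union of its cells of dimension at most $j$, and by $\Om_K$ the interior of $K^n$. The family of the cells parallel to $\R^\alpha$, oriented by $e_\alpha$, is $K_\alpha$.

Fix $T\in\cart(u)$ and $\alpha$. For a.e.\ $t\in\R^{\bar\alpha}$ the slice of $T$ by $\{x_{\bar\alpha}=t\}$ is an integer rectifiable $|\alpha|$-current of finite mass \cite[4.3]{Fe}. Let $T_t^\alpha$ be its component in $\Lambda_{|\alpha|}\R^N$. With the appropriate orientation,
\begin{equation}\label{eq:slices}
T^\alpha=\int_{\R^{\bar\alpha}}T^\alpha_t\,dt,\qquad|T^\alpha|=\int_{\R^{\bar\alpha}}|T^\alpha_t|\,dt .
\end{equation}
If $Q\subset\Om\cap\{x_{\bar\alpha}=t\}$ is an $|\alpha|$-dimensional cell, let $T_Q$ be the image under $q$ of the part of the slice lying in $Q\times\R^N$. Thus $T_Q(\omega)=T_t^\alpha(1_Q\,\omega)$. For a smooth graph $(G_v)_Q=v_\#\cur Q$, and $T_{\{x\}}=\delta_{u(x)}$ for a.e.\ $x$. If $\varphi$ is a test function on $\{a:Q+a\subset\Om\}$, Fubini's theorem gives
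\begin{equation}\label{eq:conv}
\int\varphi(a)\,T_{Q+a}(\omega)\,da=T^\alpha(\varphi_Q\,\omega),\qquad\varphi_Q(x):=\int_Q\varphi(x-x')\,d\Ha^{|\alpha|}(x').
\end{equation}
Let us test $\partial T=0$ on the forms $\varphi_Q\,dx^{\bar\alpha}\wedge\omega$, with $\omega$ of degree $|\alpha|-1$. By \eqref{eq:conv} we find that, for a.e.\ $a$,
\begin{equation}\label{eq:chain}
\partial T_Q=T_{\partial Q}\qquad\text{for all cells $Q$ of }K(\eps,a),
\end{equation}
where $T_{\partial Q}$ is the sum over the oriented faces of $Q$. We only use grids for which all these properties hold, and for which $|T_t^\alpha|(\partial Q\times\R^N)=0$ for all $Q\in K_\alpha$. This excludes a null set of parameters $a$.

If $Q\in K_\alpha$ and $f:Q\to\R^N$ is Lipschitz, we set $\vol(f,Q):=\int_Q|\partial_\alpha f|\,d\Ha^{|\alpha|}$. This is the length of a curve if $|\alpha|=1$, and the area of a parametrized disk if $|\alpha|=2$.

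\begin{Definition}[\textbf{Disk area}]\label{def:D}
A sequence of Lipschitz maps $f_i:K^k\to\R^N$ \emph{spans $T$ on $K^k$} if, for every cell $Q$ of dimension at most $k$,
$$
f_{i\#}\cur Q\wto T_Q\qquad\text{and}\qquad\sup_i\vol(f_i,Q)<+\infty .
$$
We set
\begin{align*}
\D(T,K)&:=\inf\Big\{\liminf_{i\to\infty}\sum_{|\alpha|\in\{1,2\}}\ \sum_{Q\in K_\alpha}\eps^{n-|\alpha|}\,\vol(f_i,Q):\ (f_i)\text{ spans $T$ on }K^2\Big\},\\
\D(T)&:=\liminf_{\eps\to0^+}\ \frac1{\eps^n}\int_{[0,\eps)^n}\D(T,K(\eps,a))\,da .
\end{align*}
The last integral is understood as an upper integral, so that measurability plays no role.
\end{Definition}

\section{The estimate from below}\label{sec:lower}

\begin{Proposition}\label{prop:lower}
Let $v_i\in\mathcal C^1(\Om;\R^N)$ have equibounded area, and let $G_{v_i}\wto T\in\cart(u)$. Then
$$
\D(T)\leq\liminf_{i\to\infty}\sum_{|\alpha|\in\{1,2\}}\int_\Om|\partial_\alpha v_i|\,dx .
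$$
\end{Proposition}
\begin{proof}
We may assume that the lower limit is a limit. Fix $\eps$, a cell $Q$ of side $\eps$ and dimension $j\leq2$, and a test $j$-form $\omega$ on $\R^N$. On the open set $\{a:Q+a\subset\Om\}$ consider $g_i(a):=\int_{Q+a}v_i^*\omega$. By Cartan's formula, applied first to mollifications of $v_i$,
$$
\partial_lg_i(a)=\int_{Q+a}\iota_{e_l}(v_i^*d\omega)+\int_{\partial Q+a}\iota_{e_l}(v_i^*\omega).
$$
All the integrands are bounded by a multiple of $|\M(\grad v_i)|$, so $(g_i)$ is bounded in $W^{1,1}$. By \eqref{eq:conv} it converges to $a\mapsto T_{Q+a}(\omega)$ in the sense of distributions, and hence in $L^1_{\rm loc}$.

We can therefore extract a subsequence such that, for a.e.\ $a$, we have $v_{i\#}\cur Q(\omega)\to T_Q(\omega)$ for all cells of $K(\eps,a)$ of dimension at most two and all $\omega$ in a countable dense family. Let $E_i(a)$ be the sum in Definition \ref{def:D} computed for $f_i=v_i$. Any further subsequence along which $E_i(a)$ is bounded spans $T$ on $K^2$. Thus $\D(T,K(\eps,a))\leq\liminf_iE_i(a)$ for a.e.\ $a$. The mean value of $E_i$ does not exceed $\sum_{|\alpha|\in\{1,2\}}\int_\Om|\partial_\alpha v_i|$, and Fatou's lemma concludes the proof.
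\end{proof}

\section{Approximation by staircases}\label{sec:stair}

\subsection{Hypotheses on $T$ and statement}
We consider a current $T\in\cart(u)$ that satisfies one of the following conditions:
\begin{itemize}
\item[(T1)] $\D(T)<+\infty$;
\item[(T2)] $u\in W^{1,p}(\Om;\R^N)$ and $T\in\cart_p(u)$, where $2\leq p<n$.
\end{itemize}

\begin{Theorem}[\textbf{Staircase approximation}]\label{teo:stair}
In case \textup{(T1)} there is a local approximation $(v_i)$ of $T$ such that
\begin{equation}\label{eq:low}
\limsup_i\sum_{|\alpha|\in\{1,2\}}\int_{\Om_i}|\partial_\alpha v_i|\,dx\leq\D(T)
\end{equation}
and, for all $|\alpha|\geq3$,
\begin{equation}\label{eq:high}
\limsup_i\int_{\Om_i}|\partial_\alpha v_i|\,dx\leq|T^\alpha|(U).
\end{equation}
In case \textup{(T2)} there is a local approximation $(v_i)$ of $T$ such that $(|\grad v_i|^p)$ is equi-integrable and \eqref{eq:high} holds for all $|\alpha|>p$.
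\end{Theorem}

\subsection{An extension result}
The first lemma is essentially contained in \cite{Wh}. We give the proof, since we need to control also the current carried by the extension.

\begin{Lemma}\label{lem:white}
Let $Q$ be a cell of dimension $j\geq3$, let $B\subset\R^N$ be an open ball and let $f:\partial Q\to B$ be Lipschitz. Let $R$ be an integral $j$-current with compact support in $B$ and $\partial R=f_\#\cur{\partial Q}$. For every $\eta>0$ there is a Lipschitz extension $f:Q\to B$ such that $\vol(f,Q)\leq\mass(R)+\eta$ and $f_\#\cur Q-R$ has flat norm at most $\eta$.
\end{Lemma}
\begin{proof}
The map $f$ is a uniform limit of piecewise affine maps with equibounded Lipschitz constants. The affine homotopies between $f$ and these maps have vanishing $j$-volume. We place one of them on a collar of $\partial Q$ and subtract from $R$ the current that it carries. In this way we reduce to the case in which $f$ is piecewise affine. By Theorem \ref{teo:FF}(b) we may then assume that $R$ is polyhedral.

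Choose a convex polytope in $B$ containing $f(\partial Q)$ and the support of $R$. Triangulate it so that its $(j-1)$-skeleton $Y$ contains $f(\partial Q)$, and
$$
R=\sum_l\cur{\Delta_l},\qquad\mass(R)=\sum_l\Ha^j(\Delta_l)
$$
for finitely many oriented $j$-simplices $\Delta_l$, repeated according to their multiplicity. Choose disjoint $j$-simplices $\Delta_l'$ in the interior of $Q$, and define $f$ on $\Delta_l'$ as an orientation preserving affine bijection onto $\Delta_l$.

The space $Y$ is $(j-2)$-connected, and $j-1\geq2$. By the Hurewicz theorem, $\pi_{j-1}(Y)$ is naturally isomorphic to $H_{j-1}(Y)$, which is the group of the simplicial $(j-1)$-cycles. Therefore the identity $f_\#\cur{\partial Q}=\partial R$ says that $[f_{|\partial Q}]=\sum_l[f_{|\partial\Delta_l'}]$ in $\pi_{j-1}(Y)$. It follows that $f$ extends to $Q\setminus\bigcup_l\Delta_l'$ with values in $Y$. By relative simplicial approximation the extension can be taken piecewise affine. It has zero $j$-volume, so $f_\#\cur Q=R$ and $\vol(f,Q)=\mass(R)$.
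\end{proof}

To handle unbounded maps we use the truncations $\Pi_r(y):=\varrho_r(|y|)\,y/|y|$. Here $\varrho_r$ is smooth, $0\leq\varrho_r'\leq1$, $\varrho_r(t)=t$ for $t\leq r$, and $\varrho_r$ is constant for $t\geq2r$. The map $\Pi_r$ is bounded and $1$-Lipschitz, and $\grad\Pi_r$ vanishes at infinity.

\begin{Lemma}\label{lem:ext}
Let $2\leq k\leq n$ and let $(f_i)$ span $T$ on $K^k$. There is a sequence $(g_i)$ spanning $T$ on $K^n$ such that $g_i=\Pi_{r_i}\circ f_{l_i}$ on $K^k$ for some $r_i,l_i\to\infty$, and
$$
\limsup_i\vol(g_i,Q)\leq\mass(T_Q)\qquad\text{whenever }\dim Q>k .
$$
\end{Lemma}
\begin{proof}
Fix $r$ and set $T_Q^r:=\Pi_{r\#}T_Q$. Since all the currents $T_Q$ have finite mass, the $T^r_Q$ are integral currents with compact support and they satisfy \eqref{eq:chain}. Let $g_i:=\Pi_r\circ f_i$ on $K^k$. If $\omega$ is a test form of positive degree, then $\Pi_r^*\omega$ vanishes at infinity. As the volumes of the maps $f_i$ are bounded, we get $g_{i\#}\cur Q\wto T_Q^r$ for $1\leq\dim Q\leq k$. The same is obvious for the vertices.

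Let $j>k$. Suppose that the maps $g_i$ have been defined on $K^{j-1}$, that they are uniformly bounded, and that $g_{i\#}\cur Q\wto T_Q^r$ with bounded volumes on each cell of $K^{j-1}$. If $Q$ is a $j$-cell, the cycles $g_{i\#}\cur{\partial Q}-\partial T_Q^r$ have bounded masses and supports, and converge weakly to zero. By Theorem \ref{teo:FF}(a) they bound integral currents $R_i$, supported in a fixed ball, with $\mass(R_i)\to0$. We apply Lemma \ref{lem:white} with $R=T_Q^r+R_i$ and $\eta=1/i$. It gives uniformly bounded extensions with $g_{i\#}\cur Q\wto T_Q^r$ and $\limsup_i\vol(g_i,Q)\leq\mass(T_Q^r)\leq\mass(T_Q)$.

By induction the maps $g_i$ are defined on $K^n$. Since $T_Q^r\to T_Q$ in mass as $r\to\infty$, a diagonal sequence has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{teo:stair}}
We set $k:=0$ in case (T1), and $k:=\lfloor p\rfloor$ in case (T2).

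\step{1}{Definition of the collapsing maps $\kappa_s$.}
Fix a grid $K=K(\eps,a)$. On each of its cubes we use the coordinates $\tilde x\in[-1,1]^n$ obtained by translation and dilation. Let $m$ be the $(k+1)$-th smallest of the numbers $|\tilde x_1|,\dots,|\tilde x_n|$. For $0\leq s<1$, let $\kappa_s$ be the map whose $l$-th coordinate is
$$
\frac{\tilde x_l}{\max\{m,s\}},\qquad\text{truncated to the interval }[-1,1].
$$
For $s>0$ these formulas define a Lipschitz map $\kappa_s:K^n\to K^n$, with $|\grad\kappa_s|\leq C/\max\{m,s\}$. On $\{m>s\}$ it coincides with $\kappa_0$, which takes values in $K^k$. Up to a null set, $\{m<s\}$ is the union of the sets
$$
Q_s:=\Big\{x\in\Om_K:\ |x_l-c_l|<\frac{s\eps}2\ \text{ for }l\in\beta,\quad|x_l-c_l|<\frac{(1-s)\eps}2\ \text{ for }l\notin\beta\Big\},
$$
where $Q\in K_\beta$, $|\beta|>k$, and $c$ is the center of $Q$. On $Q_s$ we have $\kappa_s(x)=c+(x-c)_\beta/s\in Q$.

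Let $f:K^n\to\R^N$ be Lipschitz and let $|\alpha|>k$. Then $\partial_\alpha(f\circ\kappa_s)$ vanishes a.e.\ on $\{m>s\}$, and also on $Q_s$ unless $\alpha\subseteq\beta$. If $\alpha\subsetneq\beta$, the integral of its norm over $Q_s$ is $O(s^{|\beta|-|\alpha|})$. Changing variables in the sets $Q_s$ with $\beta=\alpha$, we obtain
\begin{align}
\limsup_{s\to0^+}\int_{\Om_K}|\partial_\alpha(f\circ\kappa_s)|\,dx&\leq\sum_{Q\in K_\alpha}\eps^{n-|\alpha|}\,\vol(f,Q),\label{eq:k1}\\
\lim_{s\to0^+}G^\alpha_{f\circ\kappa_s}(\varphi\,\omega)&=\sum_{Q\in K_\alpha}f_\#\cur Q(\omega)\int_{Q^*}\varphi\,d\Ha^{n-|\alpha|}\label{eq:k2}
\end{align}
for $\varphi\in\mathcal C_c^\infty(\Om_K)$ and test forms $\omega$. Here $Q^*$ is the $(n-|\alpha|)$-dimensional cube of side $\eps$ that is orthogonal to $Q$ and has the same center.

In case (T2) we also have, for every Borel function $g\geq0$,
\begin{equation}\label{eq:k3}
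\int_{\{m<s\}}|\grad(f\circ\kappa_s)|^p\,dx=O(s^{k+1-p}),\qquad
\int_{\Om_K}\frac{g\circ\kappa_0}{m^p}\,dx\leq C\eps^{n-k}\int_{K^k}g\,d\Ha^k .
\end{equation}
To check the second estimate, consider the part of a cube where $m=|\tilde x_{k+1}|$ and $\tilde x':=(\tilde x_1,\dots,\tilde x_k)\in(-m,m)^k$. There $\kappa_0=(\tilde x'/m,\pm1,\dots,\pm1)$, and the change of variables produces the factor $\int_0^1m^{k-p}\,dm$, which is finite because $p<k+1$.

\step{2}{Choice of the grids.}
If $g\in L^1(\R^d)$, the Riemann sums $\eps^d\sum_{t\in a+\eps\Z^d}g(t)$ converge to $\int g$ as $\eps\to0^+$, in the mean with respect to $a\in[0,\eps)^d$. This is clear for $g\in\mathcal C_c(\R^d)$, and follows in general by density. We apply this fact to the countably many functions
$$
t\mapsto|T_t^\alpha|(U),\qquad t\mapsto T_t^\alpha(\varphi\,\omega),\qquad t\mapsto\int_{\Om\cap\{x_{\bar\alpha}=t\}}(|\grad u|-M)_+^p\,d\Ha^k .
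$$
Here $\varphi$ and $\omega$ range over countable dense families of test functions and forms. The last functions are used only in case (T2), for $|\alpha|=k$ and $M=0,1,2,\dots$

Moreover $\kappa_0(x)=x+\eps\,\psi((x-a)/\eps)$ for a bounded $\Z^n$-periodic map $\psi$. Hence the mean value of $\|u\circ\kappa_0-u\|_{L^1(\Om_K)}$ with respect to $a$ tends to zero, by the continuity of translations in $L^1$.

Enumerate all these quantities. We choose $\eps_i\to0^+$ so fast that the first $i$ of them are within $1/i$ of their limits, for $a$ in a subset of $[0,\eps_i)^n$ of relative measure at least $1-1/i$. In case (T1) we take $\eps_i$ from a sequence that realizes the lower limit defining $\D(T)$. Since $\D(T,K)\geq0$, on a part of positive measure of this subset we then have $\D(T,K(\eps_i,a))\leq\D(T)+o(1)$.

In this way we find grids $K=K(\eps_i,a_i)$, with $a_i$ outside any prescribed null set, along which all the above quantities converge and, in case (T1), $\limsup_i\D(T,K)\leq\D(T)$. The oscillation of $\varphi$ on $Q\cup Q^*$ is $O(\eps_i)$. Thus \eqref{eq:slices} gives
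\begin{equation}\label{eq:riemann}
\limsup_i\sum_{Q\in K_\alpha}\eps_i^{n-|\alpha|}\mass(T_Q)\leq|T^\alpha|(U),\qquad
\lim_i\sum_{Q\in K_\alpha}T_Q(\omega)\int_{Q^*}\varphi=T^\alpha(\varphi\,\omega).
\end{equation}
We set $\Om_i:=\Om_{K(\eps_i,a_i)}$.

\step{3}{Conclusion in case (T1).}
On the $i$-th grid, take a sequence that spans $T$ on $K^2$ and along which the sum in Definition \ref{def:D} converges to at most $\D(T,K)+1/i$. Extend it to $K^n$ by Lemma \ref{lem:ext}; the truncations do not increase lengths and areas. We define $v_i:=f\circ\kappa_s$, where $f$ is a sufficiently late element of the extended sequence, and then $s$ is sufficiently small.

Formulas \eqref{eq:k1}, \eqref{eq:k2} and \eqref{eq:riemann} give \eqref{eq:low}, \eqref{eq:high}, and $G_{v_i}^\alpha\wto T^\alpha$ for $\alpha\neq\emptyset$. At the vertices $f$ is as close to $u$ as we wish, so we can also ensure that $v_i-u\circ\kappa_0\to0$ in measure. Hence $v_i\to u$ in measure, that is, $G_{v_i}^\emptyset\wto T^\emptyset$.

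\step{4}{Conclusion in case (T2).}
Fix $u_l\in\mathcal C^\infty(\overline\Om;\R^N)$ with $\sum_l\|u_l-u\|_{W^{1,p}}<+\infty$. By Fubini's theorem we may choose the grids so that $u_l\to u$ and $\grad u_l\to\grad u$ in $L^p$ of each cell. Since $T^\alpha=G_u^\alpha$ for $|\alpha|\leq k$, we may also assume that $T_Q(\omega)=\int_Q\langle\omega(u),\partial_\alpha u\rangle$ for $Q\in K_\alpha$ and $|\alpha|\leq k$. As $k\leq p$, it follows that $(u_l)$ spans $T$ on $K^k$.

Since $k\geq2$, we can extend this sequence by Lemma \ref{lem:ext}. We define $v_i:=f\circ\kappa_s$ as in {\tt Step 3}, where now $f=\Pi_r\circ u_l$ on $K^k$ with $r$ and $l$ large. As before, \eqref{eq:high} holds and $G_{v_i}^\alpha\wto T^\alpha$ for $|\alpha|>k$. Using \eqref{eq:k3} we can ensure in addition that $v_i\to u$ in measure and that $\int_{\{m<s\}}|\grad v_i|^p\to0$. On $\{m>s\}$ we have, for every $M$,
$$
|\grad v_i|^p\leq C\,\frac{M^p}{m^p}+C\,\frac{(|\grad u|-M)_+^p\circ\kappa_0}{m^p}+C\,\frac{|\grad u_l-\grad u|^p\circ\kappa_0}{m^p}.
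$$
The first term is obtained by rescaling a fixed periodic locally integrable function, so it is equi-integrable. By \eqref{eq:k3} and {\tt Step 2}, the upper limit of the integral of the second term is at most $C\int_\Om(|\grad u|-M)_+^p$. The integral of the third term tends to zero if $l$ is chosen large enough for each $i$. Since $M$ is arbitrary, $(|\grad v_i|^p)$ is equi-integrable.

In particular the areas are equibounded. By Theorem \ref{teo:structure} and Remark \ref{rem:equi}, every limit point of $(G_{v_i})$ belongs to $\cart_p(u)$. Its components with $|\alpha|\leq k$ are therefore $G_u^\alpha=T^\alpha$, and so $G_{v_i}\wto T$.\qed

\section{Straightening the staircases}\label{sec:straight}

\subsection{Hypotheses on the sequence and statement}
Let $T\in\cart(u)$ and let $(v_i)$ be a local approximation of $T$. We consider the following conditions:
\begin{itemize}
\item[(v1)] for every $\alpha$, the measures $|G_{v_i}^\alpha|$ converge narrowly in $U$ to a measure of the form $\mu^\alpha=\vartheta^\alpha\|T\|$;
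\item[(v2)] for $\|T\|$-a.e.\ $z$ we have $\vartheta^\alpha(z)=|\vec T^\alpha(z)|$ whenever $|\alpha|\leq j(z)$;
\item[(v3)] $u\in W^{1,p}(\Om;\R^N)$, $T\in\cart_p(u)$, and $(|\grad v_i|^p)$ is equi-integrable.
\end{itemize}

\begin{Theorem}[\textbf{Straightening}]\label{teo:straight}
If \textup{(v1)} and \textup{(v2)} hold, there is a local approximation $(w_i)$ of $T$ such that
$$
\limsup_i\A(w_i,\Om_i)\leq\mass(T).
$$
If \textup{(v3)} holds as well, we can also require that $\limsup_i\int_{\Om_i}|\grad w_i|^p\leq\int_\Om|\grad u|^p$.
\end{Theorem}

\subsection{A deformation of the source}
Let $H$ be a linear subspace of $\R^n$, oriented by the unit multivector $\vec H$. Among the sets $\alpha$ with $|\alpha|=n-\dim H$ that maximize $|\langle\vec H,e_\alpha^*\rangle|$, let $\alpha(H)$ be the first in a fixed order. Then $\R^n=H\oplus\R^{\alpha(H)}$, and we denote by $P_H$ the projection onto $H$ with kernel $\R^{\alpha(H)}$. It is a Borel function of $H$, and $|P_H|\leq C$ by Cramer's rule. Note that $P_{\R^n}=I$.

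\begin{Lemma}\label{lem:source}
Let $\nu$ be a finite Borel measure on $\Om$. Let $Z$ be the union of disjoint Borel sets $Z_0,\dots,Z_{n-1}\subset\Om$, where $Z_d$ is countably $d$-rectifiable and $\nu\rest Z_d\ll\Ha^d$. Define $\widehat P(x):=P_H$ if $x\in Z_d$ and $H$ is the approximate tangent space of $\nu\rest Z_d$ at $x$, and $\widehat P(x):=I$ if $x\notin Z$.

Then there are smooth diffeomorphisms $\phi_h$ of $\Om$, each equal to the identity outside a compact set, such that $\phi_h\to\id$ uniformly and
$$
\int_\Om|\grad\phi_h-\widehat P|^n\,d\nu+\int_{\Om\setminus Z}\Big|\,\|(\grad\phi_h)^{-1}\|^p\det\grad\phi_h-1\Big|\,d\nu\ \longrightarrow\ 0 .
$$
\end{Lemma}
\begin{proof}
Fix $\eta>0$. For $\nu$-a.e.\ $x_0\in Z_d$ the measures $r^{-d}\nu(x_0+r\,\cdot)$ converge to a positive multiple of $\Ha^d\rest H$, and $x_0$ is a Lebesgue point of $\widehat P$ and of $1_Z$ with respect to $\nu$. Take $\zeta\in\mathcal C_c^\infty(B_1;[0,1])$, and let $\phi^0$ be the flow at time $t$ of the vector field $-\zeta(x)(x-P_Hx)$. The points of $H$ are fixed, and
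$$
\grad\phi^0=P_H+e^{-t\zeta}(I-P_H)\qquad\text{on }H .
$$
We choose $\zeta$ and $t$ so that the mean value of $|\grad\phi^0-P_H|^n$ on $H\cap B_1$ is less than $\eta$.

Now $\phi^0$ is a fixed smooth diffeomorphism. Hence, for all small $r$, the map $\phi(x):=x_0+r\phi^0((x-x_0)/r)$ satisfies, on the closed ball $B$ of center $x_0$ and radius $r$,
$$
\int_B|\grad\phi-\widehat P|^n\,d\nu+\int_{B\setminus Z}\Big|\,\|(\grad\phi)^{-1}\|^p\det\grad\phi-1\Big|\,d\nu\leq\eta\,\nu(B).
$$
By the Vitali--Besicovitch covering theorem, finitely many disjoint such balls, contained in $\Om$ and with radii less than $\eta$, cover $Z$ up to a set of $\nu$-measure at most $\eta$. We define $\phi$ as above in each of them, and as the identity elsewhere. The expression in the statement is then at most $\eta\,\nu(\Om)+C\eta$, and $|\phi-\id|\leq2\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:straight}}
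Set $\mu:=\sum_\alpha\mu^\alpha$, and note that $\mu^\emptyset=T^\emptyset$. If (v3) holds, by Remark \ref{rem:equi} we may assume that
$$
(\id,v_i)_\#\big((1+|\grad v_i|)^p\Le^n\big)\to\lambda\quad\text{narrowly},\qquad\lambda\ll T^\emptyset .
$$
If (v3) is not assumed, we set $\lambda:=0$, and all the statements involving $p$ are to be ignored. We fix $\eta\in(0,1)$ and write $\eta':=\eta\,(1+\mass(T))$.

\step{1}{Description of the tangent planes.}
For $\|T\|$-a.e.\ $z$ set
$$
H(z):=\pi(\Tan(z)),\qquad P(z):=P_{H(z)},\qquad\alpha(z):=\alpha(H(z)).
$$
Thus $\dim H(z)=n-j(z)$ and $|\alpha(z)|=j(z)$. There is a unique linear map $L(z):\R^n\to V(z)^\perp$, vanishing on $\R^{\alpha(z)}$, such that
$$
\Tan(z)=\{(x,L(z)x+y):\ x\in H(z),\ y\in V(z)\}.
$$
At $\|T\|$-a.e.\ $z=(x,y)$ with $j(z)=0$ we have $L(z)=\grad u(x)$. For linear maps $A:\R^n\to\R^n$ and $L:\R^n\to\R^N$ define
$$
J_\alpha(A,L):=\Big|\bigwedge_{l\notin\alpha}(Ae_l,Le_l)\Big| .
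$$
The vectors $(P(z)e_l,L(z)e_l)$, $l\notin\alpha(z)$, are a basis of the orthogonal complement of $\{0\}\times V(z)$ in $\Tan(z)$. Moreover $P(z)e_l-e_l\in\R^{\alpha(z)}$. Therefore
\begin{equation}\label{eq:J}
J_{\alpha(z)}(P(z),L(z))\ |\vec T^{\alpha(z)}(z)|=1 .
\end{equation}

\step{2}{Choice of a family of balls.}
At $\|T\|$-a.e.\ $z_0$ the following properties hold:
\begin{itemize}
\item[-] $\|T\|$ has an approximate tangent plane, and (v2) and \eqref{eq:J} are valid;
\item[-] $z_0$ is a Lebesgue point, with respect to $\|T\|$, of $\vartheta^\alpha$, $d\lambda/d\|T\|$ and $|\grad u|^p\vartheta^\emptyset$;
\item[-] the functions $\alpha(\cdot)$, $P(\cdot)$ and $V(\cdot)$ are approximately continuous at $z_0$;
\item[-] if $j(z_0)>0$ then $d\lambda/d\|T\|$ vanishes at $z_0$ and, under (v3), $j(z_0)>p$.
\end{itemize}
Fix such a point and take it as the origin. We write $j,V,P,L,\alpha_0$ for the values at $z_0$ of the functions of {\tt Step 1}, and $q_V(z)$ for the orthogonal projection of $y$ on $V$.

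Let $\tau,r\in(0,1)$. Let $B\subset U$ be the closed ball of radius $r$, and $B'$ the open ball of radius $(1-\tau)r$, both centered at $z_0$. Let $\chi(z):=\zeta(z/r)$, where $\zeta\in\mathcal C_c^\infty(B_1;[0,1])$ depends only on $\tau$ and equals one on $B_{1-\tau}$. We define
\begin{align*}
\gamma(z)&:=1+|L|+|\grad\chi(z)|\,\big(|Lx+q_V(z)-y|+r^2\big),\\
\Gamma&:=\big\{z\in B':\ \alpha(z)=\alpha_0,\ \ q_V(\{0\}\times V(z))=V,\ \ J_{\alpha_0}(P(z),L)\leq(1+\eta)J_{\alpha_0}(P,L)\big\},\\
\mu_B&:=\mu\rest(B\setminus\Gamma)+\sum_{|\alpha|<j}\mu^\alpha\rest B,\qquad\quad
\lambda_B:=\begin{cases}\lambda\rest B&\text{if }j>0,\\ \lambda\rest(B\setminus B')&\text{if }j=0.\end{cases}
\end{align*}
Here $\Gamma$ is understood as a Borel subset of the rectifiable set carrying $T$.

Keep $\tau$ fixed and let $r\to0^+$. The function $Lx+q_V(z)-y$ vanishes on $\Tan(z_0)$. Hence $\gamma(r\,\cdot)$ converges uniformly on the unit ball to a continuous function that equals $1+|L|$ on $\Tan(z_0)$. We also have $(\mu_B+\lambda_B)(B')=o(\|T\|(B))$, since $\vartheta^\alpha(z_0)=0$ for $|\alpha|<j$ by (v2). Finally $\|T\|(B\setminus B')/\|T\|(B)$ tends to $1-(1-\tau)^n$. It follows that, if $\tau$ is small enough depending on $z_0$, then for all small $r$
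\begin{gather}
\int\gamma^n\,d\mu_B+\int\gamma^p\,d\lambda_B+(1+|L|)\,r\int_B\gamma^n\,d\mu\ \leq\ \eta^2\,\|T\|(B),\label{eq:ball1}\\
J_{\alpha_0}(P,L)\,\mu^{\alpha_0}(B)\leq(1+\eta)\,\|T\|(B),\label{eq:ball2}\\
|L|^p\mu^\emptyset(B)\leq\int_B|\grad u|^p\,d\mu^\emptyset+\eta\,\|T\|(B)\qquad\text{if }j=0 .\label{eq:ball3}
\end{gather}
For \eqref{eq:ball2} we used (v2) and \eqref{eq:J}.

Since $\mu+\lambda\ll\|T\|$, the Vitali--Besicovitch theorem provides a finite disjoint family $\mathcal B$ of such balls for which
\begin{equation}\label{eq:rest}
(\mu+\lambda)(U_0)\leq\eta,\qquad U_0:=U\setminus\bigcup_{B\in\mathcal B}B .
\end{equation}
We do not indicate the dependence of $j,V,L,\gamma,\Gamma,\dots$ on $B\in\mathcal B$.

\step{3}{Definition of the maps $w_i$.}
Let $B\in\mathcal B$ with $j>0$, and identify $V$ isometrically with $\R^j$. Given $b\in[0,r^2)^j$, we divide $V$ into cubes of side $r^2$ with centers $c\in b+r^2\Z^j$. For $\rho\in(0,1)$ we set, on the cube of center $c$,
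$$
\delta(t):=\frac{2|t-c|_\infty}{r^2},\qquad\delta_\rho:=\max\{\delta,\rho\},\qquad\Psi(t):=c+\frac{t-c}{\delta_\rho(t)} .
$$
The Lipschitz map $\Psi:V\to V$ dilates each small cube $\{\delta\leq\rho\}$ onto the whole cube, and sends the rest of the cube to its boundary. Define
$$
g_\rho:=\rho^{-j}\,1_{\{\delta\leq\rho\}},\qquad\Xi_\rho:=\delta_\rho^{1-j}+g_\rho\geq1 .
$$
Then $|\Psi(t)-t|\leq Cr^2$, $|\grad\Psi|\leq C/\delta_\rho$ and $|\det\grad\Psi|\leq g_\rho$. Hence all the minors of $\grad\Psi$ are bounded by $C\,\Xi_\rho$. If $j=0$ we set $\Psi:=0$ and $\delta=\delta_\rho=g_\rho=\Xi_\rho:=1$. We regard these functions as functions of $z$, by composition with $q_V$. For fixed $z$, their mean values with respect to $b$ satisfy
\begin{equation}\label{eq:means}
{\rm mean}(\Xi_\rho)\leq C,\qquad{\rm mean}(\delta^{-p})\leq C .
\end{equation}
The second estimate holds because, under (v3), either $j=0$ or $j>p$.

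We define $\Phi(z):=y$ on $U_0$, and
$$
\Phi(z):=y+\chi(z)\big(Lx+\Psi(q_V(z))-y\big)\qquad\text{on }B\in\mathcal B,
$$
in the coordinates centered at the center of $B$. Set $\Theta(z):=(x,\Phi(z))$. In $B$, the matrix $\grad\Theta$ is the sum of $\chi\grad(\Psi\circ q_V)$ and of a matrix bounded by $C\gamma$. Expanding the minors of a sum, we find in $B$, for every $s\in[0,1]$,
\begin{equation}\label{eq:Theta}
|\Theta-\id|\leq C(1+|L|)r,\qquad|\grad\Theta|\leq\frac{C\gamma}{\delta_\rho},\qquad\big|\Lambda_n\big((1-s)I+s\grad\Theta\big)\big|\leq C\gamma^n\,\Xi_\rho .
\end{equation}
The map $\Theta$ is the restriction of a smooth map on each of finitely many relatively closed sets covering $U$, and these estimates hold for each piece. So the chain rule can be applied to its compositions with Lipschitz maps.

Finally, let $\phi$ be a smooth diffeomorphism of $\Om$ equal to the identity outside a compact set. For $i$ large we have $\phi(\Om_i)=\Om_i$, and we define
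$$
\tilde v_i(x):=\Phi(x,v_i(x)),\qquad w_i:=\tilde v_i\circ\phi^{-1}.
$$
The parameters $b$ and $\rho$ of each ball, and the map $\phi$, will be chosen in {\tt Steps 5} and {\tt 6}.

\step{4}{Estimate of the area of the graph of $w_i$.}
The graph of $w_i$ is the image of the graph of $v_i$ under $F(z):=(\phi(x),\Phi(z))$. Set $c_\phi(x):=C(1+|\grad\phi(x)|)^n$, with $C$ large. We claim that
$$
|\Lambda_n\grad F\,(e_\alpha^*\wedge\partial_\alpha v_i)|\leq I_\alpha\,|\partial_\alpha v_i|,\qquad
I_\alpha:=\begin{cases}
c_\phi&\text{in }U_0,\\
c_\phi\,\gamma^n\,\Xi_\rho&\text{in }B\setminus B',\text{ and in $B'$ if }|\alpha|<j,\\
J_\alpha(\grad\phi,L)\,g_\rho&\text{in $B'$ if }|\alpha|=j,\\
0&\text{in $B'$ if }|\alpha|>j .
\end{cases}
$$
The first case is clear, and the second follows from \eqref{eq:Theta}. For the last two, observe that in $B'$ we have $F(z)=(\phi(x),Lx+\Psi(q_V(z)))$. Thus $\grad F$ maps $e_l$ to $(\grad\phi\,e_l,Le_l)$, and it maps $\{0\}\times\R^N$ into the $j$-dimensional space $\{0\}\times V$, with $j$-dimensional Jacobian at most $g_\rho$.

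The functions $I_\alpha$ are bounded and upper semicontinuous, because the expression used on the closed shell $B\setminus B'$ dominates the others. By (v1) and the triangle inequality,
\begin{equation}\label{eq:area}
\limsup_i\A(w_i,\Om_i)\leq\sum_\alpha\int I_\alpha\,d\mu^\alpha\leq\int_\Om c_\phi\,d\mathfrak b_\rho+\sum_{B\in\mathcal B}\ \sum_{|\alpha|=j}\int_\Om J_\alpha(\grad\phi,L)\,d\sigma^\alpha_{B,\rho},
\end{equation}
where
$$
\mathfrak b_\rho:=\pi_\#\Big(\mu\rest U_0+\sum_{B\in\mathcal B}\gamma^n\,\Xi_\rho\,\mu_B\Big),\qquad\sigma^\alpha_{B,\rho}:=\pi_\#\big(g_\rho\,\mu^\alpha\rest\Gamma\big).
$$

\step{5}{Concentration on rectifiable sets: choice of $b$ and $\rho$.}
Fix $B\in\mathcal B$ with $j>0$, and $|\alpha|=j$. For $z\in\Gamma$ the map $q_V:\Tan(z)\to V$ is onto. By the coarea formula
$$
\mu^\alpha\rest\Gamma=\int_V\mu^\alpha_t\,dt,\qquad\mu_t^\alpha\ll\Ha^{n-j}\rest\Gamma_t,\qquad\Gamma_t:=\Gamma\cap q_V^{-1}(t).
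$$
For a.e.\ $t$ the set $\Gamma_t$ is countably $\Ha^{n-j}$-rectifiable, with tangent space $\Tan(z)\cap\ker q_V$ at almost every point $z$. On this space $\pi$ is injective, because $q_V$ is injective on $\{0\}\times V(z)$. Its image is therefore the whole of $H(z)$.

By Lebesgue's differentiation theorem, for a.e.\ $b$ the measures $\sigma_{B,\rho}^\alpha$ converge narrowly, as $\rho\to0^+$, to the finite sum
$$
\sigma_B^\alpha:=r^{2j}\sum_{c\in b+r^2\Z^j}\pi_\#\mu_c^\alpha .
$$
The mean value of $\sigma_B^\alpha(\Om)$ with respect to $b$ is $\mu^\alpha(\Gamma)$. By the area formula, for a.e.\ $b$ the following holds:
\begin{itemize}
\item[(R)] $\sigma_B^\alpha$ is absolutely continuous with respect to $\Ha^{n-j}$ and is concentrated on a countably $(n-j)$-rectifiable set. At $\sigma_B^\alpha$-a.e.\ point its tangent space equals $H(z)$ for some $z\in\Gamma$.
\end{itemize}
If $j=0$, all this is trivially true for $\sigma_B^\emptyset:=\sigma_{B,\rho}^\emptyset\leq\Le^n$.

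Now set
$$
E_\rho:=\int\gamma^n\,\Xi_\rho\,d\mu_B+\int\frac{\gamma^p}{\delta^p}\,d\lambda_B+(1+|L|)\,r\int_B\gamma^n\,\Xi_\rho\,d\mu .
$$
By \eqref{eq:ball1} and \eqref{eq:means}, its mean value with respect to $b$ is at most $C\eta^2\|T\|(B)$. By \eqref{eq:ball2} and Fatou's lemma, the mean value of
$$
J_{\alpha_0}(P,L)\,\sigma_B^{\alpha_0}(\Om)+\frac1\eta\,\liminf_{l\to\infty}E_{1/l}
$$
is at most $(1+C\eta)\|T\|(B)$. Hence for each ball we can fix $b$ satisfying (R), and a sequence of values $\rho\to0^+$, such that
\begin{equation}\label{eq:choice}
J_{\alpha_0}(P,L)\,\sigma_B^{\alpha_0}(\Om)\leq(1+C\eta)\|T\|(B),\qquad E_\rho\leq C\eta\,\|T\|(B).
\end{equation}
From now on, $\rho\to0^+$ means that each ball follows its own sequence. By \eqref{eq:rest} and \eqref{eq:choice} we have $\mathfrak b_\rho(\Om)\leq C\eta'$. The part of $\mathfrak b_\rho$ that depends on $\rho$ is supported in a fixed compact set. So we may assume that $\mathfrak b_\rho$ converges narrowly to a measure $\mathfrak b$ with $\mathfrak b(\Om)\leq C\eta'$.

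\step{6}{Choice of $\phi$.}
We first estimate the $p$-energy. We have $\grad\tilde v_i=\grad v_i$ where $(x,v_i(x))\in U_0$, and $\grad\tilde v_i=L$ where $(x,v_i(x))\in B'$ with $j=0$. Elsewhere $|\grad\tilde v_i|\leq C\gamma\,\delta_\rho^{-1}(1+|\grad v_i|)$ by \eqref{eq:Theta}. We change variables, pass to the limit as in {\tt Step 4}, and then use $\delta_\rho\geq\delta$. This gives
\begin{equation}\label{eq:energy}
\limsup_i\int_{\Om_i}|\grad w_i|^p\,dx\leq\int_\Om\|(\grad\phi)^{-1}\|^p\det\grad\phi\ d\mathfrak w,
\end{equation}
where
$$
\mathfrak w:=\pi_\#\Big(\lambda\rest U_0+C\sum_{B\in\mathcal B}\frac{\gamma^p}{\delta^p}\,\lambda_B+\sum_{B\in\mathcal B,\ j=0}|L|^p\,\mu^\emptyset\rest B\Big).
$$
The measure $\mathfrak w$ does not depend on $\rho$, and $\mathfrak w\ll\Le^n$. By \eqref{eq:ball3}, \eqref{eq:rest} and \eqref{eq:choice} we have $\mathfrak w(\Om)\leq\int_\Om|\grad u|^p+C\eta'$.

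Let
$$
\nu:=\mathfrak b+\mathfrak w+\sum_{B\in\mathcal B}\sum_{|\alpha|=j}\sigma_B^\alpha .
$$
For $d<n$, by (R) there is a countably $d$-rectifiable Borel set $Z_d$ carrying all the measures $\sigma_B^\alpha$ with $n-j=d$. After removing an $\Ha^d$-null set from each $Z_d$, we may assume that these sets are disjoint and that $\nu\rest Z_d\ll\Ha^d$. Their union $Z$ is Lebesgue negligible. Let $\widehat P$ and $(\phi_h)$ be given by Lemma \ref{lem:source}.

We take $\phi=\phi_h$, and denote by $\operatorname{Lim}$ the iterated upper limit in which first $i\to\infty$, then $\rho\to0^+$, and finally $h\to\infty$. The integrands in \eqref{eq:area} are continuous functions of $\grad\phi$ with growth of order at most $n$. Since $|\widehat P|\leq C$, we obtain
$$
\operatorname{Lim}\A(w_i,\Om_i)\leq C\,\mathfrak b(\Om)+\sum_{B\in\mathcal B}\ \sum_{|\alpha|=j}\int_\Om J_\alpha(\widehat P,L)\,d\sigma_B^\alpha .
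$$
By (R) and the locality of approximate tangent spaces, for $\sigma_B^\alpha$-a.e.\ $x$ we have $\widehat P(x)=P(z)$ for some $z\in\Gamma$. Both $P(z)$ and $L$ vanish on $\R^{\alpha_0}$. Hence $J_\alpha(P(z),L)=0$ if $|\alpha|=j$ and $\alpha\neq\alpha_0$. For $\alpha=\alpha_0$ we use the definition of $\Gamma$ and \eqref{eq:choice}. We conclude that
\begin{equation}\label{eq:final1}
\operatorname{Lim}\A(w_i,\Om_i)\leq\mass(T)+C\eta' .
\end{equation}
Since $\mathfrak w\leq\nu$ and $\mathfrak w(Z)=0$, Lemma \ref{lem:source} and \eqref{eq:energy} also give
\begin{equation}\label{eq:final2}
\operatorname{Lim}\int_{\Om_i}|\grad w_i|^p\,dx\leq\int_\Om|\grad u|^p\,dx+C\eta' .
\end{equation}

\step{7}{The graphs of $w_i$ are close to $T$.}
Let $\omega$ be a test $n$-form in $U$. The maps $\Theta$ and $\phi\times\id$ are the identity when $x$ lies outside a compact subset of $\Om$. So for $i$ large we can apply the homotopy formula to the affine homotopies, with no boundary terms. By \eqref{eq:Theta},
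\begin{align*}
|G_{\tilde v_i}(\omega)-G_{v_i}(\omega)|&\leq C\|d\omega\|_\infty\sum_{B\in\mathcal B}(1+|L|)\,r\int_B\gamma^n\,\Xi_\rho\,d\|G_{v_i}\|,\\
|G_{w_i}(\omega)-G_{\tilde v_i}(\omega)|&\leq\|d\omega\|_\infty\,\|\phi_h-\id\|_\infty\int_{\Om_i}c_{\phi_h}\,|\M(\grad\tilde v_i)|\,dx .
\end{align*}
By (v1) and \eqref{eq:choice}, the upper limit of the first right-hand side is at most $C\eta'\|d\omega\|_\infty$. To estimate the last integral, we repeat {\tt Step 4} with the identity in place of $\phi$ and with the continuous weight $c_{\phi_h}$. Its upper limit as $i\to\infty$ and $\rho\to0^+$ is at most $C\max_{\mathcal B}(1+|L|)^n\int c_{\phi_h}\,d\nu$, which is bounded with respect to $h$. Since $\phi_h\to\id$ uniformly,
\begin{equation}\label{eq:final3}
\operatorname{Lim}|G_{w_i}(\omega)-T(\omega)|\leq C\eta'\,\|d\omega\|_\infty .
\end{equation}
The constants in \eqref{eq:final1}, \eqref{eq:final2} and \eqref{eq:final3} do not depend on $\eta$. We let $\eta\to0^+$ and take a diagonal sequence.\qed

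\section{Proof of Theorems \ref{teo:primo} and \ref{teo:secondo}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{teo:primo}]
We have $|\M(\grad v)|\leq\sum_\alpha|\partial_\alpha v|\leq2^{n/2}|\M(\grad v)|$. Hence the first inequality in (i) follows from Theorem \ref{teo:stair} and Lemma \ref{lem:boundary}. The second follows from Proposition \ref{prop:lower} and the lower semicontinuity of the total variation.

To prove (ii), suppose that $\D(T)$ is finite and let $(v_i)$ be given by Theorem \ref{teo:stair}. From \eqref{eq:low} and lower semicontinuity we get $\mass_2(T)\leq\D(T)$. If equality holds, then $|G_{v_i}^\alpha|(U)\to|T^\alpha|(U)$ for every $\alpha$. Therefore $|G_{v_i}^\alpha|\to|T^\alpha|$ narrowly, and (v1), (v2) hold. Theorem \ref{teo:straight} and Lemma \ref{lem:boundary} give $\rel(T)\leq\mass(T)$, while the opposite inequality is always true.

Conversely, let $v_i\in\mathcal C^1(\Om;\R^N)$ satisfy $G_{v_i}\wto T$ and $\A(v_i,\Om)\to\mass(T)$. By Theorem \ref{teo:resh} we have $\int_\Om|\partial_\alpha v_i|\to|T^\alpha|(U)$ for every $\alpha$. Proposition \ref{prop:lower} then gives $\D(T)\leq\mass_2(T)$.

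The last assertions follow from \eqref{eq:gap}, which is a consequence of Theorem \ref{teo:structure} and Remark \ref{rem:equi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:secondo}]
If $p\geq n$ then $\cart_p(u)=\{G_u\}$, and any sequence of smooth maps converging to $u$ in $W^{1,p}$ has the required properties.

Let $p<n$ and $T\in\cart_p(u)$, and take the sequence given by Theorem \ref{teo:stair} in case (T2). It satisfies (v3). For $|\alpha|>p$, \eqref{eq:high} implies that $|G_{v_i}^\alpha|\to|T^\alpha|$ narrowly, and the same holds for $\alpha=\emptyset$. For $1\leq|\alpha|\leq p$, by Remark \ref{rem:equi} a subsequence of $|G_{v_i}^\alpha|$ converges narrowly to a measure $\mu^\alpha\ll T^\emptyset$. Thus (v1) holds. Where $j(z)>0$ and $|\alpha|\leq p$, both $\vartheta^\alpha(z)$ and $\vec T^\alpha(z)$ vanish almost everywhere. Where $j(z)=0$, condition (v2) involves only $\alpha=\emptyset$. Hence (v2) holds too.

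Theorem \ref{teo:straight} and Lemma \ref{lem:boundary} now give $w_i\in\mathcal C^\infty(\overline\Om;\R^N)$ with $G_{w_i}\wto T$, $\A(w_i,\Om)\to\mass(T)$ and $\limsup_i\int_\Om|\grad w_i|^p\leq\int_\Om|\grad u|^p$. By Remark \ref{rem:equi}, $w_i\to u$ in $L^1$. The Poincar\'e inequality and the uniform convexity of $L^p$ imply that $w_i\to u$ in $W^{1,p}$. This proves the first assertion, and shows that $\rel_p(u,\Om)\leq\mass(T)$ for all $T\in\cart_p(u)$.

Now let $v_i\in\mathcal C^1(\Om;\R^N)$ have equibounded area and converge to $u$ strongly in $W^{1,p}$, or weakly if $p$ is not an integer. Then $(\partial_\alpha v_i)$ is equi-integrable for $|\alpha|\leq p$. By Theorem \ref{teo:structure} and Remark \ref{rem:equi}, there is $T\in\cart_p(u)$ with $\mass(T)\leq\liminf_i\A(v_i,\Om)$. Finally, the minimum in \eqref{eq:formula} is attained when $\cart_p(u)\neq\emptyset$, since this class is closed under weak convergence with bounded masses.
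\end{proof}

\section{Two applications}\label{sec:appl}
Let $n=N\geq3$, $n-1<p<n$ and $u\in W^{1,p}(\Om;\R^n)$. If $G_u+S\in\cart_p(u)$, the only nonzero component of $S$ is the one with $\alpha=\{1,\dots,n\}$. It is a real measure on $U$, which we denote by $\varsigma_u$. There is at most one such current. Indeed the difference of two of them has no boundary, so the corresponding measure has vanishing derivatives with respect to $y$, and being finite it is zero.

\begin{Corollary}[\textbf{Relaxation of the Jacobian}]\label{cor:jac}
Let $n=N\geq3$ and $n-1<p<n$. Let $W$ be a convex function with $0\leq W(A)\leq c\,(1+|A|^p)$. Let $h:\R\to[0,+\infty)$ be convex, with $h^\pm:=\lim_{t\to\pm\infty}h(t)/|t|\in(0,+\infty)$. For $u\in W^{1,p}(\Om;\R^n)$ set
$$
\overline{\mathcal F}(u):=\inf\Big\{\liminf_i\int_\Om\big(W(\grad v_i)+h(\det\grad v_i)\big)dx:\ v_i\in\mathcal C^1(\Om;\R^n),\ v_i\wto u\text{ in }W^{1,p}\Big\}.
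$$
Then $\overline{\mathcal F}(u)$ is finite if and only if $\cart_p(u)\neq\emptyset$, and in this case
$$
\overline{\mathcal F}(u)=\int_\Om\big(W(\grad u)+h(\det\grad u)\big)dx+h^+\varsigma_u^+(U)+h^-\varsigma_u^-(U).
$$
In particular the relaxed total variation of the Jacobian equals $\int_\Om|\det\grad u|\,dx+|\varsigma_u|(U)$.
\end{Corollary}
\begin{proof}
The function $f(\xi):=\xi^\emptyset\,h(\xi^{\{1,\dots,n\}}/\xi^\emptyset)$ extends to a continuous, convex and positively one-homogeneous function on $\{\xi^\emptyset\geq0\}$. If $T$ is the element of $\cart_p(u)$, the right-hand side equals $\int_\Om W(\grad u)\,dx+\int f(\vec T)\,d\|T\|$.

An admissible sequence with bounded energy has equibounded area, because $p>n-1$ and $h^\pm>0$. As in Section \ref{sec:proofs}, its graphs subconverge to an element of $\cart_p(u)$. The inequality $\geq$ then follows from lower semicontinuity. The inequality $\leq$ follows from Theorem \ref{teo:resh}, applied to the sequence given by Theorem \ref{teo:secondo}.
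\end{proof}

We now return to the relaxation in $L^1$.

\begin{Corollary}[\textbf{Isolated singularities}]\label{cor:point}
Let $n\geq4$, $N\geq1$, $x_0\in\Om$, and let $u\in W^{1,2}(\Om;\R^N)\cap W^{1,n}_{\rm loc}(\Om\setminus\{x_0\};\R^N)$. Then
$$
\rel(u,\Om)=\min\{\mass(T):\ T\in\cart(u)\}.
$$
If this number is finite, it is attained by a current whose vertical part lies over a shortest segment joining $x_0$ to $\partial\Om$.
\end{Corollary}
\begin{proof}
By \eqref{eq:gap} we may assume that $\cart(u)$ contains a current $G_u+S$ of least mass. Let $x_0=0$, let $r$ be the distance of $0$ from $\partial\Om$, and let $e$ be a unit vector with $re\in\partial\Om$. The map $F(x,y):=(|x|e,y)$ is $1$-Lipschitz and proper from $B_r\times\R^N$ to $U$. Set $S':=F_\#(S\rest(B_r\times\R^N))$, so that $\mass(S')\leq\mass(S)$.

The locally flat chain $\partial S=-\partial G_u$ is supported in $\{0\}\times\R^N$, where $F$ is the identity. The image of a flat chain depends only on the restriction of the map to its support \cite[4.1.15]{Fe}, and therefore $\partial S'=\partial S$ in $U$. Since $S'$ lies over a segment, its tangent planes have at least $n-1\geq3$ vertical dimensions. Thus $G_u+S'\in\cart_2(u)$, and by Theorem \ref{teo:secondo}
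$$
\rel(u,\Om)\leq\rel_2(u,\Om)\leq\mass(G_u+S')\leq\mass(G_u+S)\leq\rel(u,\Om).\qedhere
$$
\end{proof}

\section{Appendix: some useful results on currents}\label{sec:app}

\begin{Theorem}[\textbf{Structure and closure}]\label{teo:structure}
If $T\in\cart(u)$, then $u\in{\rm BV}(\Om;\R^N)$, $\M(\grad u)$ is integrable, and $T\rest\{\vec T^\emptyset\neq0\}=G_u$.

Moreover, let $(T_i)$ be a sequence of integer rectifiable $n$-currents in $U$ with bounded masses, such that each compact subset of $U$ meets the support of $\partial T_i$ only for finitely many $i$. Then a subsequence converges weakly to an integer rectifiable current $T$ with finite mass and no boundary in $U$. If $T_i^\emptyset\wto(\id,u)_\#\Le^n$ with $u\in L^1(\Om;\R^N)$, then $T\in\cart(u)$.
\end{Theorem}
\begin{proof}
See \cite[Vol.~I, Sections 4.2.2 and 4.2.3]{GMS} and \cite[4.2.16, 4.2.17]{Fe}.
\end{proof}

\begin{Theorem}[\textbf{Small fillings and polyhedral approximation}]\label{teo:FF}
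Let $B\subset\R^N$ be an open ball and let $j\geq2$.
\begin{itemize}
\item[(a)] If integral $(j-1)$-cycles supported in $\overline B$ have bounded masses and converge weakly to zero, then they bound integral currents supported in $\overline B$ whose masses tend to zero.
\item[(b)] An integral $j$-current $R$ with compact support in $B$ and polyhedral boundary is the flat limit of integral polyhedral chains $R_i$ in $B$ with $\partial R_i=\partial R$ and $\mass(R_i)\to\mass(R)$.
\end{itemize}
\end{Theorem}
\begin{proof}
Assertion (a) follows from \cite[4.2.17]{Fe} and the cone construction. For (b), by \cite[4.2.21]{Fe} $R$ is a flat limit of integral polyhedral chains, with convergence of the masses and of the masses of the boundaries. The boundaries are then corrected by means of (a). The correcting currents have polyhedral boundary, so they can be taken polyhedral by the deformation theorem \cite[4.2.9]{Fe}.
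\end{proof}

\begin{Theorem}[\textbf{Reshetnyak}]\label{teo:resh}
Let $T_i\wto T$ be currents in $U$ with bounded masses, and let $f\geq0$ be a positively one-homogeneous function on $n$-vectors. If $f$ is convex and lower semicontinuous, then $\int f(\vec T)\,d\|T\|\leq\liminf_i\int f(\vec T_i)\,d\|T_i\|$. If $f$ is continuous and $\mass(T_i)\to\mass(T)$, then $\int f(\vec T_i)\,d\|T_i\|\to\int f(\vec T)\,d\|T\|$.
\end{Theorem}
\begin{proof}
See \cite[Theorems 2.38 and 2.39]{AFP}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} E. Acerbi, G. Dal Maso, New lower semicontinuity results for polyconvex integrals, \emph{Calc. Var. Partial Differential Equations} 2 (1994), 329--371.
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{BES} G. Bellettini, A. Elshorbagy, R. Scala, The $L^1$-relaxed area of the graph of the vortex map, arXiv:2107.07236.
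\bibitem{BP} G. Bellettini, M. Paolini, On the area of the graph of a singular map from the plane to the plane taking three values, \emph{Adv. Calc. Var.} 3 (2010), 371--386.
\bibitem{BPT} G. Bellettini, M. Paolini, L. Tealdi, On the area of the graph of a piecewise smooth map from the plane to the plane with a curve discontinuity, \emph{ESAIM Control Optim. Calc. Var.} 22 (2016), 29--63; arXiv:1310.2443.
\bibitem{BSS} G. Bellettini, R. Scala, G. Scianna, Upper bounds for the relaxed area of $\mathbb S^1$-valued Sobolev maps and its countably subadditive interior envelope, arXiv:2307.06885.
\bibitem{Be} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} 167 (1991), 153--206.
\bibitem{CM} S. Carano, D. Mucci, Strict BV relaxed area of Sobolev maps into the circle: the high dimension case, arXiv:2311.18777.
\bibitem{DG} E. De Giorgi, On the relaxation of functionals defined on cartesian manifolds, in \emph{Developments in Partial Differential Equations and Applications to Mathematical Physics}, Plenum Press, 1992.
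\bibitem{DP} G. De Philippis, Weak notions of Jacobian determinant and relaxation, \emph{ESAIM Control Optim. Calc. Var.} 18 (2012), 181--207.
\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{FFM} I. Fonseca, N. Fusco, P. Marcellini, On the total variation of the Jacobian, \emph{J. Funct. Anal.} 207 (2004), 1--32.
\bibitem{GMS93} M. Giaquinta, G. Modica, J. Sou\v cek, Graphs of finite mass which cannot be approximated in area by smooth graphs, \emph{Manuscripta Math.} 78 (1993), 259--271.
\bibitem{GMS} M. Giaquinta, G. Modica, J. Sou\v cek, \emph{Cartesian Currents in the Calculus of Variations I, II}, Springer, 1998.
\bibitem{HL} F. Hang, F.-H. Lin, Topology of Sobolev mappings II, \emph{Acta Math.} 191 (2003), 55--107.
\bibitem{HaLi} R. Hardt, F.-H. Lin, Mappings minimizing the $L^p$ norm of the gradient, \emph{Comm. Pure Appl. Math.} 40 (1987), 555--588.
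\bibitem{Ma} J. Mal\'y, $L^p$-approximation of Jacobians, \emph{Comment. Math. Univ. Carolin.} 32 (1991), 659--666.
\bibitem{Mar} P. Marcellini, On the definition and the lower semicontinuity of certain quasiconvex integrals, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3 (1986), 391--409.
\bibitem{Mu98} D. Mucci, Graphs of finite mass which cannot be approximated by smooth graphs with equibounded area, \emph{J. Funct. Anal.} 152 (1998), 467--480.
\bibitem{Mu01} D. Mucci, A characterization of graphs which can be approximated in area by smooth graphs, \emph{J. Eur. Math. Soc.} 3 (2001), 1--38.
\bibitem{MS} D. Mucci, R. Scala, Explicit formulas of strict BV relaxed energies for polyconvex functionals with linear growth, arXiv:2608.03821.
\bibitem{Pa} E. Paolini, On the relaxed total variation of singular maps, \emph{Manuscripta Math.} 111 (2003), 499--512.
\bibitem{Sc} R. Scala, Optimal estimates for the triple junction function and other surprising aspects of the area functional, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 20 (2020), 491--564.
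\bibitem{Wh} B. White, Existence of least-area mappings of $N$-dimensional domains, \emph{Ann. of Math.} 118 (1983), 179--185.
\end{thebibliography}
\end{document}
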